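\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\ddb}{i\partial\bar\partial}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title{On the Levi-flat Plateau problem in $\C^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Levi-flat Plateau problem for real-analytic submanifolds of strongly pseudoconvex boundaries in $\C^{n+1}$, $n\ge2$. The critical case is $\C^3$. A compact submanifold $M$ of codimension two bounds a Levi-flat hypersurface if and only if it is nonminimal at its CR points. Nothing is assumed about the CR singularities, the topology of $M$, or the compactness of its CR orbits. The solution is unique and embedded, is real-analytic across $M$, and has finitely many singular points, each of the form $\Im f=0$ with $f$ holomorphic. Real-analytic CR functions on $M$ extend to it. The main step is a local theorem on real hypersurfaces invariant under a singular holomorphic foliation, which we prove by estimating a Liouville action from above and from below.
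\end{abstract}

\maketitle

\section{Introduction}

Let $M\subset\C^{n+1}$, $n\ge2$, be a compact real submanifold of dimension $2n$. The Levi-flat Plateau problem asks when $M$ is the boundary of a real hypersurface foliated by complex hypersurfaces. It is the nonlinear counterpart of CR extension with a real parameter. If $M$ is the image of a hypersurface in $\C^n\times\R$ under a CR map, then extension theorems such as those of Lebl, Noell, and Ravisankar \cite{LNR1,LNR2} produce a filling. In general no real parameter labels the leaves, and the leaves may be dense.

The complex tangent space $T^c_pM$ has dimension $n-1$ or $n$. In the first case $p$ is a \emph{CR point}, and in the second a \emph{CR singularity}. We say $M$ is \emph{nonminimal} at a CR point if a CR submanifold of $M$ of smaller dimension and the same CR dimension passes through it. This condition is necessary, since the leaves of a filling cut out such submanifolds, the \emph{CR orbits}. The question is whether it is sufficient.

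The problem goes back to Bishop \cite{Bishop} in $\C^2$. For $n\ge2$, Dolbeault, Tomassini, and Zaitsev \cite{DTZ1,DTZ2} treated manifolds with two elliptic CR singularities. The orbits are then spheres, and each is filled by the theorem of Harvey and Lawson \cite{HL}. Under the same hypothesis, Fang, Huang, Yin, and Zhou \cite{FHYZ} proved that the filling is regular up to the boundary when $M$ lies in a strongly pseudoconvex boundary. Real-analytic CR images of boundaries in $\C^n\times\R$ are treated in \cite{LNR3}. In all these results the orbits are the level sets of a function. The local real-analytic problem at a CR singularity was studied by Huang and Yin \cite{HY} and by Fang and Huang \cite{FH}.

Our main result needs no hypothesis on the CR singularities, the orbits, or the topology.

\begin{thm}\label{thm:main}
Let $\Omega\subset\C^{n+1}$, $n\ge2$, be a bounded strongly pseudoconvex domain with smooth boundary, and let $M\subset\partial\Omega$ be a compact real-analytic submanifold of dimension $2n$. Then $M$ is nonminimal at its CR points if and only if there is a compact set $H\subset\overline\Omega$ with $H\cap\partial\Omega=M$ and the following properties.
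\begin{enumerate}[(i)]
\item Near each $p\in H$ we have $H=\{\Im f=0\}\cap\overline\Omega$, where $f$ is holomorphic and has no critical point except possibly $p$.
\item If $p\in M$, then $df(p)\ne0$ and $\{\Im f=0\}$ is transverse to $\partial\Omega$.
\end{enumerate}
The set $H$ is unique. Every real-analytic function on $M$ that is CR at the CR points extends holomorphically to a neighborhood of $H$.
\end{thm}

Thus $H$ is an embedded real-analytic Levi-flat hypersurface with boundary $M$ and finitely many singular points. Singular points do occur (Example~\ref{ex:sing}).

The difficulty is to keep infinitely many leaves from collapsing to a point. Even for cones this is a serious matter. Applied to a cone, Theorem~\ref{thm:main} says that $\C\mathbb P^n$ contains no compact real-analytic Levi-flat hypersurface (Example~\ref{ex:cone}). For $n\ge3$ this is a theorem of Lins Neto \cite{LN}. His argument does not apply when $n=2$; see \cite{Shafikov} for the history of that question. This is why $\C^3$ is the critical case.

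Following Lins Neto, we extend the Levi foliation to a singular holomorphic foliation, and we must then locate its singular set. By an \emph{invariant hypersurface} we mean a closed nonsingular real-analytic real hypersurface that avoids the singular set and is a union of leaves. Theorem~\ref{thm:main} follows from a Hartogs theorem for such hypersurfaces.

\begin{thm}\label{thm:hartogs}
Let $X$ be a Stein manifold of dimension at least three with a singular holomorphic foliation of codimension one. Let $K\subset X$ be compact, and let $H$ be an invariant hypersurface in $X\setminus K$. Then there is a closed set $\widehat H\subset X$ that equals $H$ outside a compact set and is locally of the form $\{\Im f=0\}$, where $f$ is a holomorphic first integral with isolated critical points.
\end{thm}

The heart of the matter is local.

\begin{thm}\label{thm:local}
Let $\omega$ define a foliation with singular set $Z$ in a neighborhood $V$ of $0\in\C^{n+1}$, $n\ge2$. Let $H$ be an invariant hypersurface in $V\setminus Z$ with $0\in\overline H$. Suppose that $\varphi\le0$ on $\overline H\cap Z$, where $\varphi$ is smooth and strictly plurisubharmonic, $\varphi(0)=0$, and $d\varphi(0)\ne0$. Then $Z\subset\{0\}$ near the origin.
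\end{thm}

By Malgrange's theorem \cite{Malgrange}, the foliation then has a holomorphic first integral. Cerveau and Lins Neto \cite{CLN} obtain a meromorphic first integral when $\overline H$ is a real-analytic set. Here nothing is known in advance about $\overline H$ along $Z$.

To prove Theorem~\ref{thm:local} we solve a Liouville equation on plane sections, with a solution that blows up along $H$. Its action over a moving line is subharmonic, up to boundary terms, and is therefore bounded above. We then bound the action from below, using the resolution of the section through the origin. The two bounds are compatible only if $Z$ contains no curve.

Several ingredients are borrowed. The subharmonicity is a form of the Bogomolov inequality for Higgs bundles \cite{Simpson}, and the pointwise computation behind it is as in Demailly \cite{Demailly}. The functional is modeled on the Liouville action of Zograf and Takhtajan \cite{ZT}, and the boundary estimates on those of Loewner and Nirenberg \cite{LoN}. We also adapt the separatrix argument of Camacho and Sad \cite{CS}. Real-analyticity is used in an essential way, to extend the foliation, and we do not treat smooth $M$.

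The paper is organized as follows. In \S\ref{sec:prelim} we fill $M$ near $\partial\Omega$ and give examples. In \S\ref{sec:regular} we extend invariant hypersurfaces across regular points. The action is bounded from above in \S\ref{sec:action}. In \S\ref{sec:plane} we describe invariant hypersurfaces near a singular point in the plane, and in \S\ref{sec:growth} we bound the action from below. The three theorems are proved in \S\ref{sec:proofs}, and \S\ref{sec:further} contains further examples.

\section{Preliminaries and examples}\label{sec:prelim}

A \emph{foliation} is given locally, up to units, by a holomorphic $1$-form $\omega$ with $\omega\wedge d\omega=0$ whose zero set $Z$ has codimension at least two. Near a point of an invariant hypersurface $H$ there are holomorphic functions $g$ and $w$ with
\begin{equation}\label{eq:local}
\omega=g\,dw,\qquad g\ne0,\qquad H=\{\Im w=0\}.
\end{equation}
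Conversely, a real-analytic Levi-flat hypersurface is locally $\{\Im w=0\}$ with $dw\neq0$, and the forms $dw$ define a foliation near it.

We use the maximum principle in the following form. \emph{Let $E$ be a compact set in a Stein manifold and $Z$ an analytic subset. If $E$ contains a germ of a complex curve through each point of $E\setminus Z$, then $E\subset Z$.} To see this, write $Z=\{F=0\}$ with $F$ a holomorphic map, and maximize on $E$ the sum of $\log\|F\|$ and a strictly plurisubharmonic function.

\begin{lemma}\label{lem:collar}
Let $M\subset\partial\Omega$ be as in Theorem~\ref{thm:main} and nonminimal at its CR points. At each $p\in M$ there is a unique germ of a real-analytic Levi-flat hypersurface containing $M$, and it is transverse to $\partial\Omega$.
\end{lemma}

\begin{proof}
Let $\phi$ be a strictly plurisubharmonic defining function of $\Omega$. Suppose $p$ is a CR point. Strong pseudoconvexity makes $T^cM$ nowhere integrable. Hence the submanifolds given by nonminimality have dimension $2n-1$, and their tangent spaces are spanned by $T^cM$ and its brackets. These spaces form a real-analytic integrable distribution. A local first integral is a real-valued CR function, so by Severi's theorem it extends to a holomorphic $f$ with $df\ne0$. Then $M\subset\{\Im f=0\}$. Any other holomorphic function that is real on $M$ is constant on the orbits, so it is a real function of $f$. This gives uniqueness.

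Suppose $p$ is a CR singularity. Then $T_pM=T^c_p\partial\Omega$. In coordinates with $\phi=-\Re w+O(2)$, write $M$ as
\[
w=A(z,\bar z)+B(z,z)+\overline{C(z,z)}+O(3).
\]
The real part of the sesquilinear form $A$ is the Levi form of $\phi$. So $A$ is nondegenerate and is not a multiple of an indefinite Hermitian form. Fang and Huang \cite[Theorem 1.3]{FH} proved that a real-analytic $M$ with nondegenerate $A$, nonminimal at its CR points, lies in $\{\Im w=0\}$ in suitable holomorphic coordinates, except possibly when $n=2$ and $A$ is a multiple of an indefinite Hermitian form. This gives existence. The CR points are dense in $M$, so uniqueness follows by analytic continuation.

Finally, suppose the restriction of $\phi$ to the hypersurface were critical at $p$. Since it vanishes on $M$, its Hessian would vanish on $T_pM$ and so have at most one positive eigenvalue. But $\phi$ is strictly plurisubharmonic on a leaf of dimension $n\ge2$.
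\end{proof}

\begin{example}\label{ex:sing}
\emph{The solution may be singular.}
Let $\Omega$ be the unit ball and $f=z_0^2+\dots+z_n^2$. Then $M=\{\Im f=0\}\cap\partial\Omega$ is nonsingular, and its unique filling is singular at the origin.
\end{example}

\begin{example}
\emph{Every CR orbit may be dense.}
Let $\lambda$ be irrational and
\[
\Omega=\{(\log|z_0|)^2+(\log|z_1|)^2+|z_2|^2<1\},\qquad M=\partial\Omega\cap\{|z_0|=|z_1|^\lambda\}.
\]
The orbits are cut out by the leaves $\log z_0-\lambda\log z_1=ic$, $c\in\R$, and each is dense in $M$. So the theorem of Harvey and Lawson cannot be applied orbit by orbit.
\end{example}

\begin{example}
\emph{The hypotheses of Theorems~\ref{thm:hartogs} and \ref{thm:local} are needed.}
The set $\{|x|=|y|\}$ is an invariant hypersurface for $x\,dy-y\,dx$ in $\C^2\setminus\{0\}$, and it has no extension as in Theorem~\ref{thm:hartogs}. Its product with $\C$ shows that some condition on $\overline H\cap Z$ is needed in Theorem~\ref{thm:local}.
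\end{example}

\section{Extension at regular points}\label{sec:regular}

\begin{lemma}\label{lem:box}
Let $p$ be a regular point of a foliation with leaves of dimension $n\ge2$, and let $\psi$ be smooth and strictly plurisubharmonic with $\psi(p)=0$. There are arbitrarily small neighborhoods of $p$ to which every invariant hypersurface in $\{\psi>0\}$ extends uniquely.
\end{lemma}

\begin{proof}
It suffices to find flow boxes in which each plaque meets $\{\psi>0\}$ in a nonempty connected set. If $\psi$ is not critical on the leaf at $p$, use $\psi$ as a real coordinate along the leaves. Otherwise its real Hessian on the leaf is positive on a real two-plane. Let $\xi\in\R^2$ be coordinates in that plane, and take the box where $|\xi|<\epsilon$ and the other coordinates are much smaller than $\epsilon$. Then $\psi>0$ for $|\xi|>\epsilon/2$. In each $\xi$-disc the set $\{\psi\le0\}$ is compact and convex, so its complement is connected.
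\end{proof}

\begin{prop}\label{prop:offZ}
In the setting of Theorem~\ref{thm:hartogs}, let $Z$ be the singular set. There is an invariant hypersurface $H'$ in $X\setminus Z$ that equals $H$ outside a compact set. The set $\overline{H'}\cap Z$ is compact.
\end{prop}

\begin{proof}
Let $\phi$ be a smooth strictly plurisubharmonic exhaustion that is negative on $K$, and write $Z=\{F=0\}$. Let $\kappa$ be a smooth convex function that vanishes on $(-\infty,0]$ and is positive elsewhere. Put
\[
\psi_s=\phi+\kappa(\log\|F\|+s),\qquad U_s=\{\psi_s>0\}.
\]
For very negative $s$ we have $U_s=\{\phi>0\}$. As $s\to\infty$, the sets $U_s$ increase to $\{\phi>0\}\cup(X\setminus Z)$.

Suppose $H\cap\{\phi>0\}$ extends to an invariant hypersurface in $U_s$. Near $Z$ we have $\psi_{s'}=\phi$ for all $s'\le s+1$, so the boundary does not move there. The rest of the compact set $\partial U_s$ is covered by neighborhoods from Lemma~\ref{lem:box}. The local extensions are unique, so they patch to an extension to $U_{s'}$ for some $s'>s$. The same argument shows that two extensions that agree on $U_s$ agree on some larger $U_{s'}$. Since $U_s=\bigcup_{s'<s}U_{s'}$, there is a unique extension for every $s$.
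\end{proof}

\section{The Liouville action}\label{sec:action}

Let $B\subset\C^2$ be a ball about the origin, and let $\omega$ be a holomorphic $1$-form near $\overline B$ with finitely many zeros. Let $H$ be an invariant hypersurface in $B$. For a real function $u$ put
\[
\sigma(u)=e^u\,i\omega\wedge\bar\omega,\qquad \sL(u)=i\partial u\wedge\bar\partial u+2\sigma(u).
\]
With $g$ and $w$ as in \eqref{eq:local} and $\rho=\Im w$, the function
\begin{equation}\label{eq:u0}
u_0=-\log\bigl(2|g|^2\rho^2\bigr)
\end{equation}
satisfies $\ddb u_0=\sigma(u_0)$. Another choice of $w$ is a real function of $w$, and it changes $u_0$ by $\rho^2$ times a smooth function.

Call $u$ \emph{admissible} if it is smooth off $H$ and, near each point of $H$, the difference $v=u-u_0$ satisfies
\begin{equation}\label{eq:adm}
|\nabla^kv|\le C_k|\rho|^{7/4-k},\qquad k\ge0 .
\end{equation}
Then $\sL(u)-\sL(u_0)=O(|\rho|^{-1/4})$, while $\sL(u_0)$ is a smooth form divided by $\rho^2$. We regard $\sL(u)$ as a current by taking the Hadamard finite part. That is, we read $\rho^{-2}$ as the distribution $\Re(\rho+i0)^{-2}$. The result does not depend on the defining function. Integrals of $\sL(u)$ over complex curves transverse to $H$ are understood in the same way.

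Write $\Delta=\partial_1\bar\partial_1+\partial_2\bar\partial_2$.

\begin{lemma}\label{lem:solve}
The equation $\Delta u=e^u|\omega|^2$ has an admissible solution in $B\setminus H$. On a compact subset of $B$ without zeros of $\omega$, the constants in \eqref{eq:adm} and the bounds for $u$ away from $H$ depend only on $B$, on $\sup|\omega|$, and on $\omega$ and $H$ near that set.
\end{lemma}

\begin{proof}
Exhaust $B\setminus H$ by smoothly bounded open sets with no zero of $\omega$ on their boundaries. On each, solve the Dirichlet problem with a constant boundary value and let the constant tend to $+\infty$. By the Keller--Osserman estimate \cite{Osserman}, a solution on a ball of radius $s$ where $|\omega|\ge c$ is at most $C-2\log s$ at the center. Solutions are subharmonic, so they are also bounded above near the zeros of $\omega$. We obtain solutions that blow up at the boundary and decrease along the exhaustion. They lie above the subsolution $(|z|^2-s_0^2)\sup|\omega|^2$, where $s_0$ is the radius of $B$. Let $u$ be their limit.

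Fix $z_0\in H$ and a small half-ball $N=\{|z-z_0|<s,\ \rho>0\}$; the other side is treated in the same way. For large $C$, the function $-2\log(\rho+|z-z_0|^2)-C$ is a subsolution on $N$. On the spherical part of $\partial N$ it lies below the lower bound just found. It therefore lies below each approximating solution, and so below $u$. Letting $z_0$ vary and using the Keller--Osserman estimate, we find that $v=u-u_0$ is bounded near $H$. It satisfies
\[
\Delta v=q\,\frac{|dw|^2}{2\rho^2}\,v,\qquad q=\frac{e^v-1}{v}\ge q_0>0 .
\]
We have $\Delta\rho^a=a(a-1)|dw|^2\rho^{a-2}/4$. Choose $1<a<2$ with $a(a-1)<2q_0$, and $b>0$ with $b(b+1)<2q_0$. If $s$ is small, then $C(\rho^a+|z-z_0|^2)+\epsilon\rho^{-b}$ is a supersolution of this linear equation on $N$. For large $C$ it dominates $|v|$ near $\partial N$. Letting $\epsilon\to0$ and varying $z_0$ gives $|v|\le C\rho^a$. Hence $q\to1$ at $H$, and we may repeat the argument with $a=7/4$. Interior estimates on balls of radius comparable to $\rho$ give \eqref{eq:adm}.
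\end{proof}

\begin{lemma}\label{lem:psh}
For this solution, $\ddb\sL(u)\ge0$ as a current on $B$.
\end{lemma}

\begin{proof}
Put $\Theta=\ddb u$ and $\sigma=\sigma(u)$. Off $H$ we have $\ddb(i\partial u\wedge\bar\partial u)=-\Theta^2$. Where $\omega=g\,dw$, put $\psi=u+\log|g|^2$. Then
\[
\ddb\sigma=(\Theta+i\partial\psi\wedge\bar\partial\psi)\wedge\sigma\ge\Theta\wedge\sigma .
\]
Since $\sigma^2=0$, we obtain $\ddb\sL(u)\ge-(\Theta-\sigma)^2$. The equation says that the real $(1,1)$-form $\Theta-\sigma$ has trace zero, so its square is nonpositive.

It remains to show that $\ddb\sL(u)$ has no singular part on $H$. Write $u_0=U+h$, where $U=-\log(2\rho^2)$ and $h$ is pluriharmonic. As currents,
\[
\sL(u_0)=2\rho^{-2}\,i\,dw\wedge d\bar w+2\Re(i\partial U\wedge\bar\partial h)+i\partial h\wedge\bar\partial h ,
\]
and each term is annihilated by $\partial\bar\partial$. The form $v\,\partial u_0$ is continuous and vanishes on $H$. Hence
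$i\partial u_0\wedge\bar\partial v=-\bar\partial(iv\,\partial u_0)-v\,\sigma(u_0)$ as currents. It follows that $\ddb\sL(u)=\ddb\mathcal R$, where
\[
\mathcal R=i\partial v\wedge\bar\partial v+2(e^v-1-v)\,\sigma(u_0).
\]
By \eqref{eq:adm}, $\nabla^k\mathcal R=O(|\rho|^{3/2-k})$. So $\mathcal R$ is $C^1$ and has locally integrable second derivatives.
\end{proof}

Now suppose that $\omega$ has no zero except possibly the origin, and that $H$ is an invariant hypersurface in $B\setminus\{0\}$. We call $(\omega,H)$ \emph{smoothable} if there are forms $\omega_m\to\omega$ near $\overline B$ and invariant hypersurfaces $H_m$ for $\omega_m$ in all of $B$ that converge to $H$ off the origin. This means that $H_m\to H$ as closed subsets of $B\setminus\{0\}$ and that, locally, the functions $w$ in \eqref{eq:local} converge.

Choose linear coordinates $(x,y)$ and a small $R$ such that the restriction of $\omega$ to $\{x=0\}$ has no zero for $0<|y|\le R$. Let $\ell_r=\{x=r,\ |y|\le R\}$. Fix a cutoff $\chi(y)$ that equals $1$ for $|y|\le R/2$ and is supported in $|y|<R$. When $\ell_r$ is transverse to $H$, the \emph{action} of $u$ is
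\[
S(r)=\int_{\ell_r}\chi\,\sL(u).
\]

\begin{prop}\label{prop:upper}
If $(\omega,H)$ is smoothable, there are an admissible $u$ on $B\setminus\{0\}$ and a constant $C$ such that $S(r)\le C$ for all small $r\ne0$ for which $\ell_r$ is transverse to $H$.
\end{prop}

\begin{proof}
Let $u_m$ be the solutions given by Lemma~\ref{lem:solve}, with actions $S_m$. The estimates are uniform away from the origin. So a subsequence converges to an admissible $u$, and $S_m(r)\to S(r)$.

Let $\vartheta(x)$ be a cutoff equal to $1$ near $0$. Take its support so small that $\omega|_{\ell_x}\ne0$ on the support of $\vartheta\,d\chi$. For small $r$ put $\gamma=\vartheta(x)\log(1/|x-r|)\ge0$. For large $m$ the function $S_m$ is continuous near $r$. We may therefore test Lemma~\ref{lem:psh} against regularizations of $\chi\gamma$, and we obtain
\[
\pi S_m(r)\le\langle\sL(u_m),\beta_1+\beta_2\rangle .
\]
Here $\beta_1$ collects the terms of $\ddb(\chi\gamma)$ with a derivative of $\vartheta$, and $\beta_2$ the remaining terms with a derivative of $\chi$. The form $\beta_1$ is smooth, uniformly in $r$, and is supported away from the origin. The form $\beta_2$ is smooth in $y$ and is $O(1/|x-r|)$. On its support the lines are uniformly transverse to $H_m$, so we may integrate over the lines first. Both pairings are thus bounded independently of $r$ and of large $m$.
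\end{proof}

\section{Invariant hypersurfaces in the plane}\label{sec:plane}

In this section $\omega\not\equiv0$ is a holomorphic $1$-form on a small ball $B\subset\C^2$. The set $A$ is either the origin or a curve through the origin on which $\omega$ vanishes. The set $H$ is closed in $B\setminus A$ and satisfies \eqref{eq:local} near each of its points, where we now allow $dw$ to have zeros. We assume that no branch of $A$ lies in $\overline H$.

We use the standard theory of plane foliations; see \cite{Seidenberg,MM,MR}. There is a nontrivial composition of point blow-ups $\pi\colon Y\to B$ with the following properties. Each exceptional curve is invariant or everywhere transverse to the foliation. Curves of the second kind are called \emph{dicritical}, and they are pairwise disjoint. Each singular point is of one of two types.

A \emph{nondegenerate} point is given in suitable coordinates by
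\begin{equation}\label{eq:nondeg}
\alpha\bigl(1+O(\xi\eta)\bigr)\frac{d\xi}{\xi}+\frac{d\eta}{\eta}=0 .
\end{equation}
It is a \emph{saddle} if $\alpha>0$, a \emph{focus} if $\alpha\notin\R$, and a \emph{node} if $\alpha$ is negative and irrational. In the last two cases the error term is absent. The Camacho--Sad index of the separatrix $\{\xi=0\}$ is $-1/\alpha$.

A \emph{saddle-node} has a \emph{strong} separatrix $\{\xi=0\}$, of index zero, and a \emph{weak} one, which may be only formal. For some $p\ge1$ the punctured $\xi$-disc is covered by $2p$ sectors of opening less than $2\pi/p$, bisected by the rays $\Re\xi^p=0$. Over each sector there is a first integral with connected fibers,
\begin{equation}\label{eq:sn}
I=\tilde\eta\,\xi^{-\nu}\exp(\xi^{-p}/p),\qquad \tilde\eta=\eta+O(\xi).
\end{equation}
If the weak separatrix converges, we take it to be $\{\eta=0\}$, and then $\tilde\eta=\eta(1+O(\xi))$.

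By a \emph{curve} in $Y$ we mean an exceptional curve, a branch of the strict transform of $A$, or a convergent separatrix of a singular point. Blowing up further, we arrange that the curves have normal crossings. We also arrange that both separatrices of each node, and the strong separatrix of each saddle-node, are exceptional. The dual graph of the curves is a tree.

Let $\Lambda$ be the closure of $H$ in $Y$. Near regular points it is a union of plaques, and it contains no dicritical curve. Let $E$ be an invariant curve, given near a regular point by $\xi=0$, where $\xi$ is a first integral. We call $E$ \emph{tame with exponent} $\lambda\in\C^*$ if for small $\xi\ne0$ the set $\Lambda$ is given by
\begin{equation}\label{eq:tame}
\Im\bigl(\lambda\log\xi+c+o(1)\bigr)\in\pi\Z .
\end{equation}
Here $o(1)$ is a holomorphic function of $\log\xi$ that tends to zero as $\xi\to0$ with bounded argument. The condition does not depend on the point or on $\xi$, and $\lambda$ is determined up to sign. If $\lambda>0$, then $\Lambda$ meets a transversal in $2\lambda$ arcs ending on $E$.

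A nonexceptional curve $E\subset\Lambda$ is not a branch of $A$, so off the origin it lies in $H$. There $w$ is a real constant plus $\xi^m$, for a suitable $\xi$ and some $m\ge1$. Thus $E$ is tame with exponent $m$.

\begin{lemma}\label{lem:points}
Let $q\in\Lambda$ be a singular point.
\begin{enumerate}[(i)]
\item If $q$ is a saddle or a focus, both separatrices lie in $\Lambda$. If $\{\xi=0\}$ is tame with exponent $\lambda$, then $\{\eta=0\}$ is tame with exponent $\lambda'=\lambda/\alpha$. At a saddle, $H$ is then given by
\begin{equation}\label{eq:corner}
\Im\bigl(\lambda\log\xi+\lambda'\log\eta+c+o(1)\bigr)\in\pi\Z\qquad\text{as }\xi^\alpha\eta\to0 .
\end{equation}
\item If $q$ is a node, no separatrix is tame with a real exponent. If neither lies in $\Lambda$, then $H$ is a finite union of sets $|\xi|^\alpha|\eta|=c$.
\item If $q$ is a saddle-node, the strong separatrix lies in $\Lambda$. If it is tame, then over each sector $H$ is empty or equals $\{|I|=c\}$ for some $c>0$. In particular, the weak separatrix does not lie in $\Lambda$.
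\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $q$ be a saddle. From a point $(\xi,\eta)$, follow the leaf over the segment from $\log\eta$ to a fixed $\log\eta_0$. By \eqref{eq:nondeg}, the function $\alpha\log\xi+\log\eta$ changes by $O(|\xi^\alpha\eta|^\epsilon)$ for some $\epsilon>0$. Indeed, $|\xi\eta|$ is bounded along the path by a positive power of $|\xi^\alpha\eta|$, and the segment has length $O(|\log|\xi^\alpha\eta||)$. The same holds with $\xi$ and $\eta$ exchanged. All assertions follow.

At a focus, $H$ is given by $\log\xi+\alpha^{-1}\log\eta\in\Gamma$, where $\Gamma\subset\C$ is invariant under the lattice $2\pi i(\Z+\alpha^{-1}\Z)$. So both axes lie in $\Lambda$. If \eqref{eq:tame} holds, translate by lattice vectors with bounded imaginary part and real part tending to $-\infty$. We find that $\Gamma$ is exactly of the form $\{\Im(\lambda\zeta+c')\in\pi\Z\}$, which gives the claim.

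(ii) The closures of the leaves off the axes are the hypersurfaces $|\xi|^\alpha|\eta|=c$. So $\Lambda$ meets a transversal to an axis in circles. The values of $c$ that occur are discrete in $(0,\infty)$, and they can accumulate at $0$ or $\infty$ only if an axis lies in $\Lambda$.

(iii) Over a sector, $H=\{I\in\Gamma\}$ for some set $\Gamma$ without isolated points. On a transversal $\{\eta=\eta_0\}$ the function $\tau=\log I$ is a coordinate, and $\tau\sim\xi^{-p}/p$. There $H$ is the $2\pi i$-periodic set $\Gamma'=\{\tau:e^\tau\in\Gamma\}$. It is nonempty for some sector, so the strong separatrix lies in $\Lambda$.

Suppose this separatrix is tame, and let $\tau_0\in\Gamma'$. A disc of fixed radius about $\tau_0+2\pi im$ lies in the sector for large $m$ of one sign. In the coordinate $\log\xi$ it has diameter $O(1/|m|)$. By \eqref{eq:tame}, it meets $\Gamma'$ in a single arc, which tends to a straight segment as $|m|\to\infty$. By periodicity $\Gamma'$ is one vertical line.
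\end{proof}

\begin{prop}\label{prop:tame}
Every curve $E\subset\Lambda$ is tame with a positive exponent $J_E$. Each singular point on $E$ is a saddle, or a saddle-node whose strong separatrix is $E$. Put $J_E=0$ for the other curves, and $J=\sum J_EE$. Then $J\cdot E=0$ for every exceptional curve $E\subset\Lambda$.
\end{prop}

\begin{proof}
Group the curves in $\Lambda$ into \emph{pieces} by joining two curves that meet at a saddle or a focus. Let $T$ be a piece that contains no weak separatrix. Since $T$ is a tree, we may choose numbers $\lambda_E\ne0$, $E\subset T$, related as in Lemma~\ref{lem:points}(i). By the Camacho--Sad formula \cite{CS}, the indices on an exceptional curve $E\subset T$ add up to $E\cdot E$. Hence
\begin{equation}\label{eq:CS}
(E\cdot E-n_E)\lambda_E+\sum_{E'\subset T,\ E'\ne E}(E'\cdot E)\,\lambda_{E'}=0,
\end{equation}
where $n_E\ge0$ is the sum of the indices at the nodes on $E$.

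The matrix of this system in the unknowns attached to exceptional curves is real and negative definite. So $T$ must contain a nonexceptional curve, which is tame. By Lemma~\ref{lem:points}(i) all curves of $T$ are tame, and we may take the $\lambda_E$ to be their exponents. These are real on the nonexceptional curves, and hence on all of $T$ by \eqref{eq:CS}. Thus $T$ has no focus. Since $\alpha>0$ at saddles, the $\lambda_E$ have the same sign. By Lemma~\ref{lem:points}(ii), $T$ has no node.

Suppose some piece contains a weak separatrix. The corresponding strong separatrix lies in another piece. If that piece also contains a weak separatrix, continue. Since the dual graph is a finite tree, we reach a piece without weak separatrices, which is tame. This contradicts Lemma~\ref{lem:points}(iii) at the last saddle-node crossed. So the first part of the proof applies to every piece, and \eqref{eq:CS} becomes $J\cdot E=0$.
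\end{proof}

For a curve $E=\{\xi=0\}$, let $D_E\ge0$ be the largest integer such that $\xi^{-D_E}\pi^*\omega$ is a combination of $d\xi/\xi$ and $d\eta$ with holomorphic coefficients. It is positive if $E$ is exceptional or a branch of $A$. If $E\subset\Lambda$ is nonexceptional, then $D_E=m=J_E$. Put $D=\sum D_EE$ and $G=D-J$. Thus $G_E\ge0$ on every nonexceptional curve.

\begin{lemma}\label{lem:G}
Let $E\subset\Lambda$ be exceptional. Then $G\cdot E\le0$. If $A$ is a curve, then $G_E>0$.
\end{lemma}

\begin{proof}
Since $E$ is invariant, the residue of $\xi^{-D_E}\pi^*\omega$ along $E$ is a nonzero holomorphic section of a line bundle of degree $-D_E\,E\cdot E$. It vanishes to order at least $D_{E'}$ where another curve $E'$ meets $E$. So $D\cdot E\le0$, and $G\cdot E\le0$ by Proposition~\ref{prop:tame}.

Let $T$ be the connected component containing $E$ of the union of the exceptional curves in $\Lambda$, and let $G_T$ be the part of $G$ supported on $T$. Every other curve that meets $T$ has a nonnegative coefficient in $G$. If $A$ is a curve, then $T$ meets an exceptional curve or a branch of $A$ that does not lie in $\Lambda$, and this curve has a positive coefficient. So $G_T\cdot E'\le0$ for all $E'\subset T$, with strict inequality for some $E'$. As $T$ is connected and negative definite, all coefficients of $G_T$ are positive.
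\end{proof}

\begin{prop}\label{prop:few}
Suppose $A$ is a curve. Let $\ell$ be a line through the origin on which $\omega$ vanishes to a finite order $k-1$. Then fewer than $2k$ arcs of $H\cap\ell$ end at the origin.
\end{prop}

\begin{proof}
The line is not invariant. After further blow-ups, its strict transform crosses an invariant exceptional curve $E$ transversally at a regular point, and $k\ge D_E$. If $E\not\subset\Lambda$, there are no such arcs. Otherwise there are $2J_E<2D_E$ of them.
\end{proof}

\section{Growth of the action}\label{sec:growth}

\begin{thm}\label{thm:plane}
Let $(\omega,H)$ be smoothable, with $0\in\overline H$. Let $\ell$ be a generic line through the origin, and let $k-1$ be the order of vanishing of $\omega$ on $\ell$. Then exactly $2k$ arcs of $H\cap\ell$ end at the origin.
\end{thm}

We use \S\ref{sec:plane} with $A=\{0\}$. Let $E_1$ be the strict transform of the first exceptional curve. The strict transform of a generic $\ell$ meets $E_1$ at a regular point, the \emph{root}, and $k=D_{E_1}$. We may assume that the root is not in $\Lambda$ unless $E_1\subset\Lambda$. We must prove that $E_1\subset\Lambda$ and $G_{E_1}=0$.

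Take $\ell=\{x=0\}$ and $R$ small, and let $u$ be as in Proposition~\ref{prop:upper}. We let $r\to0$ with a fixed argument $\theta$, and we put
\[
L=\log(1/|r|),\qquad \Gamma_r=H\cap\ell_r .
\]
On $Y$, the function $x$ vanishes on the exceptional curves and on the strict transform of $\ell$. We give the latter curve the coefficients $D=J=G=0$. A \emph{corner} is a point where two of these curves meet, so the root is a corner.

Fix a Hermitian metric with logarithmic poles along these curves, and let $\mu$ be its restriction to $\ell_r$. Near a point of $E=\{\xi=0\}$ that is not a corner, $\ell_r$ is a union of graphs over the $\eta$-disc, and $\mu\asymp|d\eta|$. Near a corner $E\cap E'=\{\xi=\eta=0\}$, the function $x$ is $\xi^a\eta^b$ times a unit. There $\ell_r$ consists of $d=\gcd(a,b)$ cylinders, which we call \emph{necks}. Each has a coordinate $\zeta\in\C/2\pi i\Z$ with $\mu\asymp|d\zeta|$ and
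\[
\log\xi=\frac bd\,\zeta+\mathrm{const},\qquad \log\eta=-\frac ad\,\zeta+\mathrm{const}+O(|\xi|+|\eta|).
\]
Its length is $dL/(ab)+O(1)$. To the corner we attach the numbers
\[
\kappa=\frac{bD_E-aD_{E'}}d,\qquad j=\frac{bJ_E-aJ_{E'}}d .
\]
The \emph{straight part} of a neck with $j\ne0$ is what remains after removing a segment of length $\sqrt L$ at each end.

\begin{claim}\label{claim:geom}
For all but countably many $\theta$, the following hold as $r\to0$, after $\mu$ is modified near the saddle-nodes that are not corners.
\begin{enumerate}[(a)]
\item There are constants $\delta$ and $C$ such that, on the disc of radius $4\delta$ about any point of $\Gamma_r$, we have $\Gamma_r=\{\Im w=0\}$ and $\omega=g\,dw$. Here $w$ is a holomorphic coordinate, $C^{-1}\le|dw|_\mu\le C$, and $|dg/g|_\mu\le C$.
\item On a straight part, $\omega=c\,e^{\kappa\zeta}(1+o(1))\,d\zeta$, and $\Gamma_r$ is within $o(1)$ of a family of lines $\Im(j\zeta+c')\in\pi\Z$, with one arc near each line. The constants $c$ and $c'$ may depend on $r$.
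\item Outside the straight parts, $\Gamma_r$ has length $O(\sqrt L)$.
\end{enumerate}
\end{claim}

\begin{proof}
By compactness it suffices to work near a point $q\in\Lambda$ where $x=0$. Proposition~\ref{prop:tame} leaves the following cases.

\emph{A point of a dicritical curve, not a corner.} Here $H$ is defined by a real-analytic curve in the $\eta$-disc, and $\omega$ is $\xi^{D_E}d\eta$ times a unit. The assertions are clear.

\emph{A regular point of a tame curve $E$, not a corner.} Write $x=\xi^ah$ with $h$ a unit. On a component of $\ell_r$, the function $\Phi=J_E\log\xi+c+o(1)$ from \eqref{eq:tame} converges, modulo real constants, to
\[
-(J_E/a)\log h(0,\eta)+iJ_E\theta/a+\mathrm{const}.
\]
For generic $\theta$, no critical value of this limit has imaginary part in $\pi\Z$. Also $\omega$ is $\xi^{D_E}d\Phi$ times a function that is bounded above and below. So (a) holds with $w=\Phi$, up to a constant.

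\emph{A saddle that is not a corner.} The separatrix $\{\eta=0\}$ lies in $H$, and it has exponent $1$ because $\omega\ne0$ there. Following the leaves to a transversal $\{\xi=\xi_0\}$ as in Lemma~\ref{lem:points}, we get $H=\{\Im w=0\}$ with $w=c\,\xi^{\alpha}\eta(1+o(1))$, also across $\eta=0$. On $\ell_r$, a real multiple of $w$ converges to a function with a simple zero at $\eta=0$. The form $\omega$ is $\xi^{D_E}d\eta$ times a unit there. So (a) holds.

\emph{A corner that is a saddle or a regular point.} By \eqref{eq:corner} or \eqref{eq:tame}, $H=\{\Im\Phi\in\pi\Z\}$ with $\Phi=J_E\log\xi+J_{E'}\log\eta+c$, up to an error that tends to zero at $q$. The form $\omega$ is $\xi^{D_E}\eta^{D_{E'}}d\Phi$ times a function with a nonzero limit at $q$. On a neck, $\Phi=j\zeta+\mathrm{const}$ up to such an error. If $j\ne0$, this gives (a) and (b). If $j=0$, the imaginary part of the constant is $J_E\theta/a$ plus a fixed number. For generic $\theta$ the neck then misses $H$ near $q$.

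\emph{A corner that is a saddle-node.} Let $E=\{\xi=0\}$ be the strong separatrix. Over a sector that meets $H$, put $\tau=\log(I/c)$, so that $H=\{\Re\tau=0\}$. On a neck, \eqref{eq:sn} gives $d\tau=-\xi^{-p}(1+O(\xi))\,d\log\xi$. The form $\omega$ is $\xi^{D_E}\eta^{D_{E'}}d\log\xi$ times a function with a nonzero limit at $q$. So (a) holds near a point where $\xi=\xi_0$, with $w=i|\xi_0|^p\tau$. On the straight part $|\xi|^pL\to0$, so $\tau=(1+o(1))\xi^{-p}/p$. Hence $\Gamma_r$ has one arc in the sector, asymptotic to its bisector. The same is true of $H$ on a fixed transversal to $E$, so these directions are those of \eqref{eq:tame}. Since $J_{E'}=0$, this gives (b).

\emph{A node.} By Lemma~\ref{lem:points}(ii), $\Gamma_r$ is a bounded number of almost straight circles around each neck. Their mutual distances are bounded below, and (a) follows.

\emph{A saddle-node that is not a corner.} For generic $\theta$, on each component of $\ell_r$ near $q$ we have $|\Re\xi^{-p}|\ge c|r|^{-p/a}$. If $\Re\xi^{-p}<0$, the component misses $H$. Otherwise $\tilde\eta$ is exponentially small on $\Gamma_r$, and so $\xi^{-p}$ is constant there up to $o(1)$. Thus $\Gamma_r$ is empty or is an almost round circle $|\tilde\eta|=s(1+o(1))$. On $|\tilde\eta|\le2s$ the form $\omega$ is a constant times $(1+o(1))\,d\tilde\eta$. We replace $\mu$ near $q$ by $|d\tilde\eta|/(|\tilde\eta|+s)$, and (a) holds.

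These descriptions also give (c).
\end{proof}

Fix such a $\theta$. Let $W'$ be the union of the straight parts and the $\delta$-neighborhood of $\Gamma_r$, and let $W$ be the $\delta$-neighborhood of $W'$. On $W$ we build a function $u_*$ from the local solutions \eqref{eq:u0}, using a partition of unity with uniformly bounded derivatives. On and near the straight parts we take the local solutions close to
\begin{equation}\label{eq:model}
-\log\Bigl(2|c|^2j^{-2}e^{2\kappa\Re\zeta}\sin^2\bigl(\Im(j\zeta+c')\bigr)\Bigr),
\end{equation}
which is \eqref{eq:u0} for $\omega=ce^{\kappa\zeta}d\zeta$ and $w=e^{j\zeta+c'}$. Away from $\Gamma_r$ we use \eqref{eq:model} itself. Two local solutions differ by $\rho^2$ times a smooth function. So
\[
F=\ddb u_*-\sigma(u_*)
\]
is uniformly bounded, and it is $o(1)$ on the straight parts. Put $v=u-u_*$.

\begin{claim}\label{claim:lower}
There is $c>0$ such that
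\[
S(r)\ge4\pi L\sum_{j\ne0}\frac{d^2(\kappa^2-j^2)}{ab}+c\int_W|\nabla v|^2+c\int_{\ell_r\setminus W'}|\nabla u|^2-o(L),
\]
where the sum is over the corners with $j\neq0$.
\end{claim}

\begin{proof}
On $R/2\le|y|\le R$ all estimates are uniform, so the cutoff $\chi$ contributes $O(1)$ and we suppress it. Let $0\le\beta\le1$ be a cutoff with bounded derivatives, equal to $1$ on $W'$ and supported in $W$. The function $v$ vanishes to order $7/4$ on $\Gamma_r$, so we may integrate by parts. Using $e^v-1-v\ge0$, we obtain
\[
\int\beta\sL(u)\ge\int\beta\sL(u_*)+\int\beta\,i\partial v\wedge\bar\partial v-2\int\beta vF-2\Re\int v\,i\partial u_*\wedge\bar\partial\beta .
\]
The set $W\setminus W'$ has area $O(\sqrt L)$, and $\nabla u_*$ is bounded on it. Hence the last two terms are at most $o(\sqrt L)\|v\|_{L^2(W)}$ in absolute value. Since $v=0$ on $\Gamma_r$, the Poincar\'e inequality on the discs of Claim~\ref{claim:geom} and on unit segments of the straight parts gives
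\begin{equation}\label{eq:poincare}
\|v\|_{L^2(W)}\le C\|\nabla v\|_{L^2(W)} .
\end{equation}
Next, $(1-\beta)\sL(u)\ge(1-\beta)\,i\partial u\wedge\bar\partial u$. On $W\setminus W'$, each of $|\nabla u|^2$ and $|\nabla v|^2$ is at most twice the other plus a constant. Adding these estimates and absorbing the errors gives the claim, with $\int\beta\sL(u_*)$ in place of the sum.

The part of this integral outside the straight parts is $O(\sqrt L)$. For the function \eqref{eq:model},
\[
\sL=\Bigl(\kappa^2-j^2+\frac{2j^2}{\sin^2(\Im(j\zeta+c'))}\Bigr)\,i\,d\zeta\wedge d\bar\zeta .
\]
The finite part of the integral of $1/\sin^2$ over a period is zero. So a straight part contributes $4\pi(\kappa^2-j^2)+o(1)$ per unit length. The necks at a corner have total length $d^2L/(ab)+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
The divisor of $x$ has intersection number zero with each exceptional curve. It follows that for divisors $P$ and $Q$ supported on the exceptional curves,
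\[
\sum_{\text{corners}}\frac{(bP_E-aP_{E'})(bQ_E-aQ_{E'})}{ab}=-P\cdot Q .
\]
Let $G^e$ and $J^e$ be the exceptional parts of $G$ and $J$. Lemma~\ref{lem:G} gives $G^e\cdot J^e\le0$. Writing $\kappa^2-j^2=(\kappa-j)^2+2j(\kappa-j)$, we find
\begin{equation}\label{eq:sum}
\sum_{j\ne0}\frac{d^2(\kappa^2-j^2)}{ab}=\sum_{j\ne0}\frac{(bG_E-aG_{E'})^2}{ab}-2\,G^e\cdot J^e\ge0 .
\end{equation}
By Proposition~\ref{prop:upper}, $S(r)$ is bounded above. So Claim~\ref{claim:lower} shows that \eqref{eq:sum} vanishes and that
\begin{equation}\label{eq:small}
\int_W|\nabla v|^2+\int_{\ell_r\setminus W'}|\nabla u|^2=o(L).
\end{equation}
If $E_1\subset\Lambda$, the root has $j\ne0$ and contributes $G_{E_1}^2$ to \eqref{eq:sum}. Hence $G_{E_1}=0$, as required.

Suppose $E_1\not\subset\Lambda$. Then $H$ misses a cone about $\ell$, so $|y|\le C|r|$ on $W$. Consequently $|\omega|_\mu\le C|r|$ on $W$, and $u_*\ge2L-C$ there.

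The set $\Gamma_r$ has a point away from the noncorner saddle-nodes. Indeed, if $\Lambda$ contains an exceptional curve, then its piece contains a nonexceptional separatrix, and $\ell_r$ meets that separatrix. If not, $\Lambda$ meets a dicritical curve or contains a node, because $0\in\overline H$. Join the circle $|y|=R/2$ to such a point by a path of length $O(L)$ that avoids the neighborhoods where $\mu$ was modified. Stop the path when it first comes within $\delta/2$ of $W'$. Cover it by a chain of $O(L)$ small discs in $\ell_r\setminus W'$ with bounded overlap, the last of which lies in $W$.

On the first disc $u$ is bounded. By \eqref{eq:poincare} and \eqref{eq:small}, its mean on the last disc is at least $2L-o(L)$. By the Cauchy--Schwarz inequality and \eqref{eq:small}, the two means differ by $O(\sqrt L)\,o(\sqrt L)=o(L)$. This is a contradiction.
\end{proof}

\section{The extension at singular points}\label{sec:proofs}

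\begin{proof}[Proof of Theorem~\ref{thm:local}]
Using the Levi polynomial of $\varphi$, choose coordinates $(x,y,t)\in\C^2\times\C^{n-1}$ in which
\begin{equation}\label{eq:convex}
\Re t_1\le-c\,\|(x,y,t)\|^2\qquad\text{on }\overline H\cap Z .
\end{equation}
We may replace $t$ by $t-P(x,y)$, where $P$ has only terms of degrees three and four. The $1$-jet of such a $P$ at a point other than the origin is arbitrary. The jets of graphs on which $\omega$ restricts to zero form a set of codimension at least two. So for generic $P$, the restriction $\omega_0$ of $\omega$ to $\{t=0\}$ has no zero near the origin, except possibly the origin itself. Let $B_t$ be a small ball of fixed radius in the plane at height $t$.

We claim that $0$ lies in the closure of $H\cap B_0$. Otherwise we may shrink the radius so that $\partial B_t$ misses $\overline H$ for all small $t$. The maximum principle then gives $\overline H\cap B_t\subset Z$ for all small $t$, contradicting $0\in\overline H$.

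The set $\Pi$ where $\omega$ restricts to zero on the planes is analytic, and it is finite over the $t$-space. No open piece of $\Pi$ that is a graph over the $t$-space can lie in $H$. Such a piece would be tangent to the leaves, and $\omega$ would vanish on it. As $H$ is real-analytic, $H\cap\Pi\cap B_t$ is empty for almost every $t$. Choose such values $t\to0$ with $\Re t_1>0$. By \eqref{eq:convex}, the sets $H\cap B_t$ are closed in $B_t$. They are therefore invariant hypersurfaces in $B_t$, and they converge to $H\cap B_0$ off the origin. So $(\omega_0,H\cap B_0)$ is smoothable.

By Theorem~\ref{thm:plane}, there is a line $\C e$ in $\{t=0\}$ with the following property. The form $\omega$ vanishes on it to a finite order $k-1$, and it meets $H$ in $2k$ arcs ending at the origin.

Suppose that $Z$ contains a curve through $0$, parametrized by $\gamma(y)$. Since $Z\cap B_0=\{0\}$, the map
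\[
\Psi(x,y)=xe+\gamma(y)
\]
is finite. The set $A=\Psi^{-1}(Z)$ is a curve on which $\Psi^*\omega$ vanishes. Each of its branches maps onto a curve through $0$ in $Z$. Since $\varphi$ takes positive values on such a curve arbitrarily near $0$, the curve does not lie in $\overline H$. Thus $\Psi^*\omega$, $A$, and $\Psi^{-1}(H)$ satisfy the hypotheses of \S\ref{sec:plane}. Proposition~\ref{prop:few}, applied to the line $\{y=0\}$, says that there are fewer than $2k$ arcs. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hartogs}]
Let $H'$ be as in Proposition~\ref{prop:offZ}, and let $\widehat H$ be its closure. Let $Z'$ be the union of the components of $Z$ of positive dimension. A Stein manifold has a holomorphic function without critical points \cite{Forstneric}. Adding to its real part a small strictly plurisubharmonic function, we get a strictly plurisubharmonic $\varphi$ without critical points on the compact set $\widehat H\cap Z'$. If this set were nonempty, Theorem~\ref{thm:local} would fail at a point where $\varphi$ is maximal on it.

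So $\widehat H\cap Z$ consists of finitely many isolated points of $Z$. At such a point $p$, Malgrange's theorem \cite{Malgrange} applies: an integrable holomorphic $1$-form whose zero set has codimension at least three equals $g\,df$ with $g$ a unit. In a Milnor tube of $f$, the fibers with $p$ removed are connected \cite{Milnor}. Hence $\widehat H=f^{-1}(\Gamma)$ there for some set $\Gamma$. A transversal at a regular point of the fiber through $p$ shows that $\Gamma$ is a nonsingular real-analytic curve. Composing $f$ with a biholomorphism, we make $\Gamma$ real.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $H$ exists, then near a CR point the level sets of $f|_M$ show that $M$ is nonminimal.

Conversely, the germs of Lemma~\ref{lem:collar} patch to a real-analytic Levi-flat hypersurface $H_0$. It is closed in a neighborhood of $\partial\Omega$, and $H_0\cap\partial\Omega=M$. Its Levi foliation extends to a neighborhood $U$ of $H_0$. Let $\varpi\colon\widehat U\to\C^{n+1}$ be the envelope of holomorphy of $U$, taken component by component. It is a Stein Riemann domain containing $U$, and meromorphic functions on $U$ extend to it \cite{KS}. In particular, the ratios of the coefficients of a defining form extend. So the foliation extends to $\widehat U$.

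Let $X=\varpi^{-1}(\Omega)$, which is Stein. Let $\phi$ define $\Omega$, and take $\epsilon>0$ small. Then $H_0\cap\{-\epsilon<\phi<0\}$ is an invariant hypersurface in the complement in $X$ of the compact set $H_0\cap\{\phi=-\epsilon\}$. Let $\widehat H\subset X$ be given by Theorem~\ref{thm:hartogs}. Outside a compact set it coincides with this collar. So $\varpi\colon\widehat H\to\Omega$ is proper, and it is injective over a neighborhood of $\partial\Omega$.

The set of pairs of distinct points of $\widehat H$ with the same image is therefore compact. The images of the leaves through two such points meet in dimension at least $n-1\ge1$. So this set contains a complex curve through each of its points, and it is empty by the maximum principle. Thus $H=\varpi(\widehat H)\cup M$ has properties (i) and (ii).

Let $H_1$ be another solution. By Lemma~\ref{lem:collar} it agrees with $H$ near $\partial\Omega$. By the maximum principle, each component of the nonsingular part of $H\cap\Omega$ approaches $\partial\Omega$. Since $H_1\cap\Omega$ is a real-analytic set, it contains each of these components. So $H\subset H_1$, and by symmetry $H=H_1$.

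Finally, let $h$ be a real-analytic function on $M$ that is CR at the CR points. It extends holomorphically near the CR points by Severi's theorem. It also extends near the CR singularities by \cite[Theorem 1.1]{LNR2}, which applies because $M$ is holomorphically flat there and the sesquilinear form in the proof of Lemma~\ref{lem:collar} is nondegenerate. The local extensions are unique, so they patch. Choose $H_0$ and $U$ inside the domain of the extension. Then $h$ extends to $\widehat U$. Since $\varpi$ is injective near the compact set $\widehat H\cup M$, this gives an extension to a neighborhood of $H$.
\end{proof}

\section{Further examples}\label{sec:further}

\begin{example}
\emph{The action of a dicritical cone is unbounded.}
Take $\omega=x\,dy-y\,dx$ and $H=\{|x|=|y|\}$. The function $u=-2\log\bigl||x|^2-|y|^2\bigr|+\log2$ is admissible and solves $\ddb u=\sigma(u)$. For $|y|\gg|r|$ it is close to $-4\log|y|$ plus a constant, and $S(r)=16\pi L+O(1)$. A generic line through the origin misses $H$, so this pair is not smoothable. In contrast, for $\omega=d(xy)$ and $H=\{\Im xy=0\}$, a generic line meets $H$ in four arcs and $k=2$. This pair is smoothed by $\{\Im xy=\epsilon\}$.
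\end{example}

\begin{example}\label{ex:cone}
\emph{Cones.}
Suppose $\C\mathbb P^n$, $n\ge2$, contained a compact real-analytic Levi-flat hypersurface. The cone over it would meet the unit sphere of $\C^{n+1}$ in a manifold $M$ as in Theorem~\ref{thm:main}. The filling $H$ agrees with the cone near the sphere. By analytic continuation along rays, it contains the part of the cone in the ball. Write $H=\{\Im f=0\}$ near the origin. Then $f$ is real, and hence constant, on each complex line of the cone. So $f=f(0)$ on a real hypersurface, which is impossible. Thus there is no such hypersurface, in particular none in $\C\mathbb P^2$.
\end{example}

\end{document}
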